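\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, hmargin=2.5cm, vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumption*}{Assumption $\mathrm{I}(A,D)$}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Overcrowding and universality for zeros of random polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider systems of $n$ independent random polynomials in $n$ variables, with Kostlan weights and i.i.d.\ coefficients. For Gaussian coefficients, Shub and Smale found that the mean number of real solutions is $\sqrt{d_1\cdots d_n}$. We prove that this square root law is universal. For large comparable degrees it holds asymptotically, in every $L^p$, for every coefficient law with mean zero and variance one, including random signs. The main step is an overcrowding estimate for the solutions in a microscopic ball. The same method shows that common zeros of random holomorphic sections equidistribute in every codimension, for every non-constant coefficient law with a logarithmic tail bound.
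\end{abstract}

\maketitle

\section{Introduction}

The Kostlan--Shub--Smale system consists of the homogeneous polynomials
\begin{equation}\label{eq:system}
f_i(x)=\sum_{|\alpha|=d_i}\xi_{i,\alpha}\binom{d_i}{\alpha}^{1/2}x^\alpha,\qquad x=(x_0,\dots,x_n),\quad i=1,\dots,n,
\end{equation}
where the $\xi_{i,\alpha}$ are independent copies of a random variable $\xi$. We fix $n\geq1$ and $\theta\geq1$, and assume that $d\leq d_i\leq\theta d$, where $d$ is a large integer. A solution of $f_1=\dots=f_n=0$ is called \emph{isolated} if it is isolated among the solutions in $\CP^n$. Let $N_d$ be the number of isolated solutions lying in $\RP^n$. For real Gaussian $\xi$, Kostlan \cite{Kostlan} (for equal degrees) and Shub and Smale \cite{ShubSmale} proved that
\begin{equation}\label{eq:SS}
\E[N_d]=\sqrt{d_1\cdots d_n}.
\end{equation}
For $n=1$, Tao and Vu \cite{TaoVu} showed that the same asymptotics hold for very general coefficients. To the best of our knowledge, for $n\geq2$ the question has remained open for every law with atoms, and in particular for random signs.

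The difficulty is overcrowding. The central limit theorem gives the limiting distribution of the solutions in a ball of radius $d^{-1/2}$. But B\'ezout's theorem allows of order $d^n$ solutions, so a few exceptional balls might dominate the count. In one variable, Jensen's formula bounds the number of zeros in a disk in terms of the maximum of the function and its value at one point. For systems there is no such bound \cite{CornalbaShiffman}, and for discrete coefficients there is no density to put into the Kac--Rice formula.

Our first result is the universality of \eqref{eq:SS}.

\begin{theorem}\label{thm:real}
Let $\xi$ be real, with $\E[\xi]=0$ and $\E[\xi^2]=1$. Then, for every $1\leq p<\infty$,
\[
\E\left[\Big|\frac{N_d}{\sqrt{d_1\cdots d_n}}-1\Big|^p\right]\longrightarrow0,\qquad d\to\infty .
\]
In particular $\E[N_d]\sim\sqrt{d_1\cdots d_n}$.
\end{theorem}

It rests on the following estimate. For $x\in\CP^n$, let $n_d(x)$ be the number of isolated complex solutions, counted with multiplicity, at distance less than $d^{-1/2}$ from $x$.

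\begin{theorem}\label{thm:over}
Let $\xi$ be complex, with $\E[\xi]=0$ and $\E[|\xi|^2]=1$. There are $c,C>0$, depending only on $n$, $\theta$ and the law of $\xi$, such that for all $d$, all $x\in\CP^n$ and all $V\geq1$,
\[
\PP\left[n_d(x)\geq V\right]\leq C\exp\big(-cV^{1/(2n)}\big).
\]
Moreover, with probability at least $1-Ce^{-cd}$ every solution is isolated.
\end{theorem}

We do not claim that the exponent $1/(2n)$ is optimal. What matters is that the constants do not depend on $d$ or $x$.

One consequence is local universality. Represent $x$ by a unit vector, choose a unitary matrix $O_x$ with first column $x$ (real if $x$ is real), and put
\begin{equation}\label{eq:local}
F^x=(F^x_1,\dots,F^x_n),\qquad F_i^x(z)=f_i\big(O_x(1,z/\sqrt d)\big),\quad z\in\C^n.
\end{equation}
For an entire map $H:\C^n\to\C^n$ and $\varphi\in C_c(\R^n)$, let $\mathcal N_\varphi(H)$ be the sum of $\varphi$ over the isolated zeros of $H$ that are real.

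\begin{corollary}\label{cor:local}
Let $\xi$ be as in Theorem \ref{thm:real}, and suppose that $d_i/d\to\lambda_i$. Let $G=(G_1,\dots,G_n)$ have independent centered Gaussian components with $\E[G_i(z)G_i(w)]=e^{\lambda_iz\cdot w}$ for $z,w\in\R^n$. Fix finitely many distinct points $x\in\RP^n$, each having at least two non-zero coordinates. Then the variables $\mathcal N_\varphi(F^x)$ converge jointly, in distribution and with all moments, to independent copies of $\mathcal N_\varphi(G)$.
\end{corollary}

Our last result concerns the global distribution of complex zeros. Let $X$ be a projective manifold of dimension $n$, and let $L$ be an ample line bundle with a continuous metric $h$. Let $\nu$ be a finite measure on $X$ that is not carried by a proper algebraic subset. Let $(S^d_\alpha)$ be \emph{any} orthonormal basis of $H^0(X,L^d)$ for the norm $\|s\|_d^2=\int|s|^2_{h^d}\,d\nu$. We assume that on an open set $\Omega\subset X$, in local frames of $L$,
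\begin{equation}\label{eq:bergman}
\frac1{2d}\log\sum_\alpha|S^d_\alpha|^2\longrightarrow\phi\quad\text{locally uniformly},
\end{equation}
with a finite limit $\phi$. The local functions $\phi$ are continuous and plurisubharmonic, and they define a current $\Theta=dd^c\phi$ on $\Omega$.

This covers the two standard settings. If $h$ is smooth and positive and $\nu$ is a volume form, then $\Omega=X$ and $\Theta=c_1(L,h)$, see \cite{SZ}. For polynomials that are orthonormal for a Bernstein--Markov measure on a regular compact subset of $\C^n$, we have $\Omega=\C^n$ and $\phi$ is the extremal function of the set \cite{BloomShiffman}.

\begin{theorem}\label{thm:equi}
Assume \eqref{eq:bergman}, and let $\xi$ be any non-constant complex random variable. Let $f_i=\sum_\alpha\xi^d_{i,\alpha}S^d_\alpha$ for $1\leq i\leq n$, where for each $d$ the coefficients are independent copies of $\xi$. Let $Z_k$ be the zero cycle of $f_1,\dots,f_k$. If
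\begin{equation}\label{eq:max}
\frac1d\log^+\max_{i,\alpha}|\xi^d_{i,\alpha}|\longrightarrow0
\end{equation}
almost surely (respectively, in probability), then for every $1\leq k\leq n$,
\[
d^{-k}[Z_k]\longrightarrow\Theta^k\quad\text{weakly on }\Omega,
\]
almost surely (respectively, in probability).
\end{theorem}

Since $\dim H^0(X,L^d)\leq Cd^n$, condition \eqref{eq:max} holds in probability if $\PP[\log|\xi|>t]=o(t^{-n})$. It holds almost surely if $\E[\log^{n+1}(1+|\xi|)]<\infty$. When the coefficients for different $d$ are initial segments of fixed i.i.d.\ sequences, $\E[\log^{n}(1+|\xi|)]<\infty$ is enough.

All these results follow from a bound for $\int_Z\log|f|$ over an arbitrary analytic set $Z$ of positive dimension. We prove that bound in Section \ref{sec:log} and apply it in Sections \ref{sec:over}--\ref{sec:equi}.

\subsection{Related works}

\subsubsection{Universality for real zeros}
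Bleher and Di \cite{BleherDi} proved universality of local correlations through the Kac--Rice formula, under regularity assumptions on the coefficient law that exclude atoms. In one variable, Tao and Vu \cite{TaoVu} and Nguyen and Vu \cite{NguyenVu} treated discrete laws with $2+\eps$ moments. Flasche and Kabluchko \cite{FK} found the limiting density of real zeros assuming only a finite variance. Their scheme, a functional central limit theorem combined with uniform integrability of local counts, is the one we follow in Section \ref{sec:real}. The nodal length of a single random function of two variables reduces to one variable by Crofton's formula, see \cite{APP}. That reduction is not available for systems.

\subsubsection{Gaussian systems}
Much more than \eqref{eq:SS} is known in the Gaussian case. A central limit theorem for $N_d$ was proved by Armentano, Aza\"is, Dalmao and Le\'on \cite{AADL}, and central limit theorems for complex common zeros were recently obtained by Guo \cite{Guo}. These proofs use Gaussianity throughout.

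\subsubsection{Equidistribution}
For a single polynomial, equidistribution under logarithmic tail conditions is due to Ibragimov and Zaporozhets \cite{IZ}, Bloom and Dauvergne \cite{BD}, and Bloom, Dauvergne and Levenberg \cite{BDL}. In one variable these conditions are necessary in general \cite{IZ,BD}.

In higher codimension, the general results known to us, such as \cite{DinhSibony,BloomLevenberg,Bayraktar}, require a density or a bound on the logarithmic moments of all linear forms in the coefficients. Both requirements rule out atoms. Discrete coefficients have been treated for the monomial basis, using the fact that a resultant of integer polynomials is an integer \cite{DGS,BC}. Theorem \ref{thm:equi} needs neither a density nor arithmetic structure.

\subsubsection{Overcrowding estimates}
Our method adapts the upper bound of Mor Waknin \cite{MorWaknin} for overcrowding of zeros of hyperbolic Gaussian analytic functions, which builds on \cite{Krishnapur,BNPS}. Her argument has four steps.
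\begin{enumerate}
\item Jensen's formula turns an excess of zeros into smallness of a logarithmic integral.
\item A derivative bound spreads this smallness over an exponentially short arc.
\item Fubini's theorem, on the product of the circle and the probability space, makes the position of the arc deterministic.
\item The covariance matrix of the values at equally spaced points gives a small ball estimate.
\end{enumerate}
We carry out these steps on the common zero set of the preceding equations, in place of a circle. This set may be very singular, so we replace the rotation by a measure-preserving flow, and the pointwise derivative bound by an energy bound.

In one variable, logarithmic integrability for random signs was proved by Nazarov, Nishry and Sodin \cite{NNS}. The idea of gaining anti-concentration by letting the point vary in a short interval appears in \cite{NguyenVu}. The coverings in Claim \ref{cl:deep} are close to the Weierstrass polydisks of Binyamini and Novikov \cite{BN}.

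\subsection{Notation \& standard facts}\label{sec:notation}
\begin{itemize}
\item[--] $c$ and $C$ are positive constants that may change from line to line. They never depend on $d$, $D$, $x$ or $Z$.
\item[--] $B(y,r)$ is a Euclidean ball and $B_r=B(0,r)$. On $\CP^n$ we use the distance given by $\cos\dist(x,y)=|\langle x,y\rangle|$ for unit vectors.
\item[--] $\log^\pm=\max(\pm\log,0)$, $dd^c=\frac i\pi\partial\bar\partial$ and $\beta=dd^c|z|^2$.
\item[--] A \emph{$k$-cycle} $Z$ is a locally finite sum of irreducible analytic sets of complex dimension $k$, with positive integer multiplicities. Its volume measure $\sigma_Z$ counts multiplicities and is a constant multiple of $[Z]\wedge\beta^k$.
\item[--] For an orthogonal projection $\pi$ onto a $k$-dimensional complex subspace, $J_\pi\in[0,1]$ is the real Jacobian of $\pi$ on the tangent space of $Z$. The coordinate projections $\pi_I$ satisfy $\sum_{|I|=k}J_{\pi_I}=1$.
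\item[--] We use the following facts, see \cite{Chirka}. The current $[Z]$ is closed. If $y\in Z$, then $\sigma_Z(B(y,r))\geq cr^{2k}$ for balls within the domain (Lelong). If $f$ vanishes identically on no component of $Z$, then $dd^c(\log|f|\,[Z])$ is the current of the $(k-1)$-cycle $Z\cdot\operatorname{div}f$ (Poincar\'e--Lelong).
\item[--] The \emph{zero cycles} of $f_1,\dots,f_n$ are defined inductively. $Z_0$ is the ambient manifold. To get $Z_j$, discard from $Z_{j-1}$ the components on which $f_j$ vanishes identically, and intersect the rest with $\operatorname{div}f_j$. If nothing is discarded, these are the usual intersection cycles. In all cases $Z_j$ depends only on $f_1,\dots,f_j$, its volume is at most $Cd^j$ by B\'ezout's theorem, and every isolated solution appears in $Z_n$ with its multiplicity.
\end{itemize}

\section{The logarithmic integral over an analytic set}\label{sec:log}

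In this section $f=\sum_\alpha\xi_\alpha S_\alpha$ is a finite sum. The $S_\alpha$ are bounded holomorphic functions on $B_5\subset\C^n$, and the $\xi_\alpha$ are independent copies of a non-constant complex random variable $\xi$. We put
\[
\Lambda=1+\log^+\sup_{B_5}|f|.
\]
Let $A,D\geq1$. Our only hypothesis is that the $S_\alpha$ can interpolate at up to $D$ points.

\begin{assumption*}
Let $1\leq M\leq D$ and $0<\delta\leq1$, and let $y_1,\dots,y_M\in B_4$ be at mutual distances at least $\delta$. Then for each $a\leq M$ there is a vector $b_a$, of Euclidean length at most $(AM/\delta)^M$, such that $\sum_\alpha b_{a,\alpha}S_\alpha$ equals $1$ at $y_a$ and $0$ at the other points.
\end{assumption*}

Constants in this section depend only on $n$, $A$ and the law of $\xi$.

\begin{theorem}\label{thm:log}
Assume $\mathrm I(A,D)$. There are $c,C>0$ with the following property. Let $Z$ be a $k$-cycle in $B_5$ with $k\geq1$ and $\sigma_Z(B_5)\leq e^{cD}$, and let $1\leq s\leq D^2$. Then
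\[
\PP\Big[\Lambda\leq e^{c\sqrt s}\ \text{ and }\ \int_{B_2}\log^-|f|\,d\sigma_Z>Cs\,\sigma_Z(B_5)\Big]\leq Ce^{-c\sqrt s}.
\]
\end{theorem}

\subsubsection*{Remarks on Theorem \ref{thm:log}}
\begin{enumerate}
\item The statement is false for $k=0$, because $f$ may vanish at a given point with probability bounded below.
\item The bound is linear in the volume of $Z$ and does not depend on its singularities. This allows us to iterate it.
\item When the integral is finite, $f$ vanishes identically on no component of $Z$ that meets $B_2$.
\end{enumerate}

The proof uses two claims. The first is probabilistic and controls the sublevel sets of $|f|$ down to the level $e^{-D^2}$. The second is deterministic and handles smaller values.

\begin{claim}\label{cl:sublevel}
Assume $\mathrm I(A,D)$. There are $c_1,C>0$ such that for every $k$-cycle $Z$ in $B_5$ with $k\geq1$, and all $0\leq t\leq D^2$,
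\[
\E\Big[\Lambda^{-1}\sigma_Z\big(B_3\cap\{|f|\leq e^{-t}\}\big)\Big]\leq Ce^{-c_1\sqrt t}\,\sigma_Z(B_5).
\]
\end{claim}

\begin{claim}\label{cl:deep}
There are $c_2,C>0$, depending only on $n$, with the following property. Let $Z$ be a $k$-cycle in $B_3$ with $k\geq1$ and $\sigma_Z(B_3)\leq m$, where $m\geq1$. Let $g$ be holomorphic in $B_3$ with $|g|\leq1$, and let $\lambda>0$. If $\sigma_Z(\{|g|<e^{-\lambda}\})\leq c_2m^{-2k}$, then
\[
\int_{B_2}\log^2|g|\,d\sigma_Z\leq Cm^{4k+3}\lambda^2 .
\]
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Take $c=c_1/(100n)$. We may assume that $D$ is large, since otherwise the right-hand side exceeds $1$ for a suitable $C$. We may also assume that $Z$ meets $B_2$, so that $\sigma_Z(B_5)$ is bounded below. Put
\[
\mu(t)=\sigma_Z\big(B_3\cap\{|f|\leq e^{-t}\}\big)/\sigma_Z(B_5)\in[0,1],
\]
and consider the events
\[
E_1=\Big\{\int_s^{D^2}\mu(t)\,dt>\Lambda e^{-c_1\sqrt s/2}\Big\},\qquad E_2=\big\{\mu(D^2)>\Lambda e^{-c_1D/2}\big\}.
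\]
By Claim \ref{cl:sublevel} and Markov's inequality, $\PP[E_1\cup E_2]\leq Ce^{-c_1\sqrt s/4}$.

Suppose that neither event occurs and that $\Lambda\leq e^{c\sqrt s}$. Since $E_1$ fails,
\begin{equation}\label{eq:shallow}
\int_{B_2}\min(\log^-|f|,D^2)\,d\sigma_Z\leq\sigma_Z(B_5)\int_0^{D^2}\mu(t)\,dt\leq(s+1)\,\sigma_Z(B_5).
\end{equation}
Since $E_2$ fails, the set $Y=B_3\cap\{|f|\leq e^{-D^2}\}$ satisfies
\[
\sigma_Z(Y)\leq e^{2cD-c_1D/2}\leq e^{-c_1D/4}.
\]
So Claim \ref{cl:deep} applies with $g=e^{-\Lambda}f$, $\lambda=\Lambda+D^2$ and $m=e^{cD}$. It bounds $\int_{B_2}\log^2|g|\,d\sigma_Z$ by $Ce^{(4n+5)cD}$. As $\log^-|f|\leq\log^-|g|$ and $(4n+5)c<c_1/4$, the Cauchy--Schwarz inequality gives $\int_{B_2\cap Y}\log^-|f|\,d\sigma_Z\leq C$. Adding this to \eqref{eq:shallow} proves the theorem.
\end{proof}

\subsection{Sublevel sets}
We begin with the small ball estimate at finitely many points.

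\begin{lemma}\label{lem:points}
For points $y_1,\dots,y_M$ as in Assumption $\mathrm I(A,D)$,
\[
\PP\Big[\max_a|f(y_a)|\leq M^{-1}\big(\delta/(AM)\big)^M\Big]\leq Ce^{-cM}.
\]
\end{lemma}

\begin{proof}
Write $\boldsymbol\xi=(\xi_\alpha)$, and let $T$ be the matrix $(S_\alpha(y_a))_{a,\alpha}$. By assumption $T$ has rank $M$, and $\boldsymbol\xi-\sum_af(y_a)b_a\in\ker T$. Let $\Pi$ be the orthogonal projection onto $(\ker T)^\perp$. On the event in question,
\[
|\Pi\boldsymbol\xi|\leq\sum_a|f(y_a)|\,|b_a|\leq1 .
\]
By Lemma \ref{lem:proj} in the appendix, this has probability at most $Ce^{-cM}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:sublevel}]
Both sides are additive in $Z$, so we may assume that $Z$ is an irreducible analytic set of finite volume. We may also assume that $t$ is large. We use the parameters
\[
\tau=2e^{-t},\qquad M=\lfloor\sqrt t/2\rfloor,\qquad\Delta=e^{-M}.
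\]

\emph{Step 1: an energy bound.} Let $\chi\geq0$ be a smooth function with compact support in $B_5$, equal to $1$ on $B_4$. Put $u=\log(1+|f|^2/\tau^2)$. Since $[Z]$ is closed, we have Jensen's identity
\[
\int_Z\chi\,dd^cu\wedge\beta^{k-1}=\int_Zu\,dd^c\chi\wedge\beta^{k-1}.
\]
Here $0\leq u\leq C(\Lambda+t)$ and $\partial\bar\partial u=\tau^2(\tau^2+|f|^2)^{-2}\,\partial f\wedge\overline{\partial f}$. Writing $\nabla f$ for the gradient along $Z$, we obtain
\begin{equation}\label{eq:energy}
\int_{B_4\cap\{|f|<\tau\}}\frac{|\nabla f|^2}{\tau^2}\,d\sigma_Z\leq C(\Lambda+t)\,\sigma_Z(B_5).
\end{equation}

\emph{Step 2: a measure-preserving flow.} The measure $\sigma_Z$ is the sum of the measures $J_{\pi_I}\sigma_Z$, so it is enough to treat one of them. Write $\pi=\pi_I:\C^n\to\C^k$ and $\sigma=J_\pi\sigma_Z$, and assume that $\sigma\neq0$.

Let $Z^\circ$ be the set of regular points of $Z$ at which $\pi|_Z$ is a local biholomorphism. The measure $\sigma$ is carried by $Z^\circ$, where it is the pull-back of Lebesgue measure. Let $\mathbf v$ be the real vector field on $Z^\circ$ that projects to the first coordinate vector $e_1$. Its local flow $\Phi_r$ is injective and preserves $\sigma$. It does not depend on $f$.

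The complex singular values of $\pi$ on the tangent space are at most $1$, and $J_\pi$ is the product of their squares. The length of $\mathbf v$ is at most the inverse of the smallest one. Hence
\begin{equation}\label{eq:speed}
|\mathbf v|^2J_\pi\leq1 .
\end{equation}

The set $Z\setminus Z^\circ$ is a countable union of complex manifolds of dimension at most $k-1$. Therefore $\pi(Z\setminus Z^\circ)+\R e_1$ is a Lebesgue null set. So for $\sigma$-almost every $y$, the line $\pi(y)+\R e_1$ avoids $\pi(Z\setminus Z^\circ)$. For such $y$, the part of $Z\cap\overline{B_4}$ above any closed segment of this line is a compact subset of $Z^\circ$. Thus the trajectory of $y$ continues for as long as it stays in $\overline{B_4}$.

\emph{Step 3: from a point to an arc.} Let
\[
Q=Z^\circ\cap B_3\cap\{|f|\leq\tau/2\},\qquad Q'=Z^\circ\cap B_4\cap\{|f|<\tau\}.
\]
Say that $y\in Q$ \emph{escapes} if its trajectory does not stay in $Q'$ throughout $[0,\Delta]$. For almost every escaping $y$, there is a first time $r_*(y)\leq\Delta$ at which the trajectory reaches $|z|=4$ or $|f|=\tau$. By that time, either it has travelled a distance at least $1$, or $f$ has changed by at least $\tau/2$. With $\psi=|\mathbf v|+2|\mathbf vf|/\tau$, this gives
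\[
1\leq\Big(\int_0^{r_*(y)}\psi(\Phi_ry)\,dr\Big)^2\leq\Delta\int_0^{r_*(y)}\psi(\Phi_ry)^2\,dr .
\]
We integrate over $y$ and use the invariance of $\sigma$, followed by \eqref{eq:speed} and \eqref{eq:energy}:
\begin{equation}\label{eq:escape}
\sigma(\{y\in Q:\ y\text{ escapes}\})\leq\Delta^2\int_{Q'}\psi^2\,d\sigma\leq C\Delta^2(\Lambda+t)\,\sigma_Z(B_5).
\end{equation}

\emph{Step 4: the product space.} Let $W$ be the set of $y\in Z^\circ\cap B_3$ whose trajectory exists and stays in $B_4$ throughout $[0,\Delta]$. This set is deterministic. For $y\in W$, put $y_a=\Phi_{a\Delta/M}\,y$ for $1\leq a\leq M$. The projections of these points are equally spaced, so the points are at mutual distances at least $\delta=\Delta/M$. For large $t$,
\[
\log\big(M(AM/\delta)^M\big)=M^2+M\log(AM^2)+\log M\leq2M^2\leq\log(1/\tau),
\]
and $M\leq D$. By Lemma \ref{lem:points}, $\PP[\max_a|f(y_a)|\leq\tau]\leq Ce^{-cM}$ for each fixed $y\in W$.

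A point of $Q$ that does not escape lies in $W$ and satisfies $\max_a|f(y_a)|\leq\tau$. Fubini's theorem for $\sigma\times\PP$ therefore gives
\[
\E\big[\sigma(\{y\in Q:\ y\text{ does not escape}\})\big]\leq Ce^{-cM}\sigma_Z(B_5).
\]
Combining this with \eqref{eq:escape} and $\Lambda\geq1$, we get
\[
\E\big[\Lambda^{-1}\sigma(Q)\big]\leq C\big((1+t)e^{-2M}+e^{-cM}\big)\sigma_Z(B_5),
\]
which proves the claim.
\end{proof}

\subsection{Very small values}
We need a standard consequence of the compactness of plurisubharmonic functions in $L^2_{\rm loc}$, see \cite[Chapters 3 and 4]{Hormander}. If $u\leq0$ is plurisubharmonic in $B_{2r}\subset\C^k$, and $u\geq-a$ at some point of $B_r$, then
\begin{equation}\label{eq:psh}
\int_{B_r}u^2\leq C_kr^{2k}a^2 .
\end{equation}

\begin{proof}[Proof of Claim \ref{cl:deep}]
Let $r=\eta/m$, where $\eta<1/4$ is a small constant depending on $n$. Fix $y\in Z\cap B_2$. We first show that, near $y$, most projections present $Z$ as a branched covering of a ball of radius $2r$.

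By averaging, there is $\rho\in[1/4,3/4]$ such that the shell $\{\rho-r<|z-y|<\rho+r\}$ has $\sigma_Z$-measure at most $4mr$. Let $\{w_l\}$ be a maximal $2r$-separated subset of $\Gamma=Z\cap\{|z-y|=\rho\}$. The balls $B(w_l,r)$ are disjoint and lie in the shell. By Lelong's bound there are at most $Cmr^{1-2k}$ of them.

Let $\pi$ be the projection onto a uniformly random $k$-dimensional subspace. For each $l$, the probability that $|\pi(w_l-y)|\leq4r$ is at most $Cr^{2k}$. Call $\pi$ \emph{good} if this happens for no $l$. Then $\pi$ is good with probability at least $1-Cmr\geq1/2$, provided $\eta$ is small.

For good $\pi$, the set $\pi(\Gamma)$ avoids the ball $B'=B(\pi y,2r)$ of the subspace. So $\pi$ maps $Z'=Z\cap B(y,\rho)\cap\pi^{-1}(B')$ properly onto $B'$, as a finite branched covering. Its number of sheets $q$, counted with multiplicity, is at most $Cmr^{-2k}$, because $\pi$ does not increase volume. The product
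\[
\tilde g(x)=\prod_{w\in Z',\ \pi w=x}g(w),
\]
taken with multiplicities, is holomorphic in $B'$ and bounded by $1$.

The image of $Z'\cap\{|g|<e^{-\lambda}\}$ has measure at most $c_2m^{-2k}$. If $c_2$ is small, this is less than the measure of $B(\pi y,r)$. Hence $\log|\tilde g|\geq-q\lambda$ at some point of $B(\pi y,r)$. All the terms $\log|g(w)|$ have the same sign, so \eqref{eq:psh} gives
\[
\int_{B(y,r)}\log^2|g|\;J_\pi\,d\sigma_Z\leq\int_{B(\pi y,r)}\log^2|\tilde g|\leq Cr^{2k}q^2\lambda^2\leq Cm^2r^{-2k}\lambda^2 .
\]

At every regular point of $Z$, the random variable $J_\pi$ has the same law, and it is almost surely positive. So $J_\pi\geq c$ with probability at least $3/4$, and the mean of $J_\pi\mathbf 1_{\{\pi\text{ good}\}}$ is at least $c/4$. Averaging over good $\pi$, we conclude that
\[
\int_{B(y,r)}\log^2|g|\,d\sigma_Z\leq Cm^2r^{-2k}\lambda^2 .
\]
By Lelong's bound again, $Z\cap B_2$ is covered by at most $Cmr^{-2k}$ such balls. Summing over them proves the claim.
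\end{proof}

\section{Proof of Theorem \ref{thm:over}}\label{sec:over}

Fix $x\in\CP^n$. By \eqref{eq:local}, $F_i^x=\sum_\alpha\xi_{i,\alpha}S_{i,\alpha}$, where
\[
S_{i,\alpha}(z)=\binom{d_i}{\alpha}^{1/2}\big(O_x(1,z/\sqrt d)\big)^\alpha .
\]
The weighted monomials in \eqref{eq:system} form an orthonormal basis for the Bombieri--Weyl inner product, which is unitarily invariant. So the $S_{i,\alpha}$ are obtained by a unitary change of basis from the functions
\begin{equation}\label{eq:basis}
\Big(\frac{d_i!}{\gamma!\,(d_i-|\gamma|)!}\Big)^{1/2}d^{-|\gamma|/2}z^\gamma,\qquad|\gamma|\leq d_i .
\end{equation}
In particular $\E[|F_i^x(z)|^2]=(1+|z|^2/d)^{d_i}\leq e^{\theta|z|^2}$. The sub-mean value inequality then gives, for every $R$,
\begin{equation}\label{eq:sup}
\E\Big[\sup_{B_R}|F^x_i|^2\Big]\leq C_R .
\end{equation}

\begin{claim}\label{cl:kostlan}
For every $R\geq1$, the functions $S_{i,\alpha}(Rz)$ satisfy $\mathrm I(\sqrt n+4,d)$.
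\end{claim}

\begin{proof}
The multinomial coefficient in \eqref{eq:basis} is at least $\binom{d_i}{|\gamma|}\geq(d/|\gamma|)^{|\gamma|}$. So for $|\gamma|<M\leq d$, the monomial $z^\gamma$ is a combination of the $S_{i,\alpha}(Rz)$ whose coefficient vector has length at most $M^{M/2}$.

Given the points $y_1,\dots,y_M$, consider the affine functions
\begin{equation}\label{eq:affine}
\ell_{ab}(z)=\frac{\langle z-y_b,\,y_a-y_b\rangle}{|y_a-y_b|^2},\qquad a\neq b .
\end{equation}
The moduli of the coefficients of $\ell_{ab}$ add up to at most $(\sqrt n+4)/\delta$. The polynomial $\prod_{b\neq a}\ell_{ab}$ equals $1$ at $y_a$ and $0$ at the other points. By the triangle inequality, its coefficient vector has length at most $M^{M/2}((\sqrt n+4)/\delta)^{M-1}$.
\end{proof}

We may assume that $d$ is large, since $n_d(x)\leq(\theta d)^n$. View the zero cycles $Z_j$ in the coordinates $z$, and put
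\[
R_j=2\cdot5^{n-j},\qquad m_j=\sigma_{Z_j}(B_{R_j}).
\]
Then $m_0\leq C$ and $n_d(x)\leq m_n$. B\'ezout's theorem gives $m_j\leq Cd^n$, which is less than $e^{cd}$.

Let $s_0\leq s\leq d^2$, where $s_0$ is a large constant. Fix $1\leq j\leq n$ and condition on $f_1,\dots,f_{j-1}$. We apply Theorem \ref{thm:log}, with $D=d$, to the function $F^x_j(R_jz)$ and the correspondingly rescaled cycle $Z_{j-1}$. This cycle has dimension $n-j+1\geq1$. By \eqref{eq:sup}, $\Lambda\leq s\leq e^{c\sqrt s}$ outside an event of probability $Ce^{-s}$. Hence, with probability at least $1-Ce^{-c\sqrt s}$,
\begin{equation}\label{eq:step}
\int_{B_{2R_j}}\big|\log|F^x_j|\big|\,d\sigma_{Z_{j-1}}\leq Cs\,m_{j-1}.
\end{equation}

When \eqref{eq:step} holds, no component of $Z_{j-1}$ that meets $B_{2R_j}$ is discarded. Let $\chi\geq0$ be a cutoff function supported in $B_{2R_j}$ and equal to $1$ on $B_{R_j}$. The Poincar\'e--Lelong formula gives
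\[
m_j\leq C\int_{Z_j}\chi\,\beta^{n-j}=C\int_{Z_{j-1}}\log|F_j^x|\,dd^c\chi\wedge\beta^{n-j}\leq Cs\,m_{j-1}.
\]
Using this for $j=1,\dots,n$, we obtain
\[
\PP\left[n_d(x)>Cs^n\right]\leq Ce^{-c\sqrt s},\qquad s_0\leq s\leq d^2 .
\]
This is the stated bound for $C'\leq V\leq(\theta d)^n$. For smaller $V$ the bound is trivial, and for larger $V$ the event is empty.

Finally, take $s=d^2$ and cover $\CP^n$ by $Cd^n$ balls of radius $d^{-1/2}$. With probability at least $1-Ce^{-cd}$, \eqref{eq:step} holds for all $j$ and all the centers. Then nothing is discarded, and the solution set is the finite set $Z_n$. \qed

\section{Proof of Theorem \ref{thm:real}}\label{sec:real}

We first prove the local statement.

\begin{proof}[Proof of Corollary \ref{cor:local}]
By \eqref{eq:sup} and Montel's theorem, the laws of the maps $F^x$ are tight in the space of entire maps. The law of an entire map is determined by the joint laws of its values at real points, so it is enough to examine these.

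Fix $z\in\R^n$, and put $y=O_x(1,z/\sqrt d)$ and $p_l=y_l^2/|y|^2$. Then
\[
S_{i,\alpha}(z)^2=|y|^{2d_i}\binom{d_i}{\alpha}p^\alpha,\qquad|y|^{2d_i}\leq e^{\theta|z|^2}.
\]
Since $x$ has two non-zero coordinates, some $p_l$ converges to a number in $(0,1)$. The multinomial probability $\binom{d_i}\alpha p^\alpha$ is at most the largest atom of its $l$-th marginal, which is $O(d^{-1/2})$. So $\max_\alpha|S_{i,\alpha}(z)|\to0$, and Lindeberg's condition holds.

For real $z,w$ and distinct points $x,x'\in\RP^n$, the covariances satisfy
\begin{align*}
\E[F_i^x(z)F_i^x(w)]&=(1+z\cdot w/d)^{d_i}\longrightarrow e^{\lambda_iz\cdot w},\\
\E[F_i^x(z)F_i^{x'}(w)]&=(x\cdot x'+o(1))^{d_i}\longrightarrow0 .
\end{align*}
Hence the maps $F^x$ converge jointly in distribution to independent copies of $G$.

The vector $G(0)$ has a density and is independent of $G-G(0)$. By Sard's theorem, almost surely all real zeros of $G$ are non-degenerate. On entire maps with real coefficients, the functional $\mathcal N_\varphi$ is continuous at every map with this property. Indeed, by the inverse function theorem, a nearby map has exactly one real zero close to each of the finitely many relevant zeros. These zeros are non-degenerate, hence isolated in $\C^n$, and there are no others in the support of $\varphi$. This gives convergence in distribution.

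The support of $\varphi$ corresponds to a set covered by boundedly many balls of radius $d^{-1/2}$. By Theorem \ref{thm:over}, every moment of $\mathcal N_\varphi(F^x)$ is bounded uniformly in $d$ and $x$. So the moments converge as well.
\end{proof}

We now prove Theorem \ref{thm:real}. Passing to subsequences, we may assume that $d_i/d\to\lambda_i$. Fix a radial function $\varphi\in C_c(\R^n)$ with $\varphi\geq0$ and $\varphi(0)>0$, and put $Y_d(x)=\mathcal N_\varphi(F^x)$. A point $y\in\RP^n$ has $|z|=\sqrt d\tan\dist(x,y)$ in the coordinates centered at $x$. So each real isolated solution makes the same contribution $a_d$ to the integral of $Y_d$ against the uniform probability measure on $\RP^n$. Thus
\begin{equation}\label{eq:average}
a_dN_d=\int_{\RP^n}Y_d(x)\,dx,\qquad cd^{-n/2}\leq a_d\leq Cd^{-n/2},
\end{equation}
where $a_d$ does not depend on the law of $\xi$.

Let $\kappa=\E[\mathcal N_\varphi(G)]$. By Corollary \ref{cor:local}, for almost every pair $(x,x')$,
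\[
\E[Y_d(x)]\to\kappa,\qquad\E[Y_d(x)Y_d(x')]\to\kappa^2 .
\]
The moments of $Y_d(x)$ are uniformly bounded, so dominated convergence in \eqref{eq:average} gives
\[
\E[a_dN_d]\to\kappa,\qquad\E[(a_dN_d)^2]\to\kappa^2 .
\]
Hence $a_dN_d\to\kappa$ in $L^2$. By \eqref{eq:average} and Minkowski's inequality, $a_dN_d$ is bounded in every $L^p$. So the convergence holds in every $L^p$.

It remains to identify $\kappa$. The argument applies in particular to Gaussian $\xi$, and then \eqref{eq:SS} shows that $a_d\sqrt{d_1\cdots d_n}\to\kappa$. The lower bound on $a_d$ gives $\kappa>0$. Dividing, we obtain the theorem. \qed

\section{Proof of Theorem \ref{thm:equi}}\label{sec:equi}

It is enough to prove the almost sure statement along an arbitrary subsequence on which \eqref{eq:max} holds almost surely. The statement in probability then follows from the subsequence criterion. Fix a K\"ahler form $\omega\in c_1(L)$ and $0<\eps<1$.

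\begin{claim}\label{cl:chart}
Every point of $\Omega$ is the center of a coordinate ball $B_5\Subset\Omega$, with a frame of $L$, such that $|\phi|\leq\eps$ on $B_5$ and, for large $d$, the functions $e^{2\eps d}S^d_\alpha$ satisfy $\mathrm I(A,\sqrt d)$. The constant $A$ does not depend on $d$.
\end{claim}

\begin{proof}
Choose a frame in which $\phi$ vanishes at the given point. Let $L^q$ be very ample. Choose sections $s_0,\dots,s_n$ of $L^q$ such that $s_0\neq0$ at the point and $z_l=s_l/s_0$ are coordinates centered there. After multiplying $s_1,\dots,s_n$ by a large constant, $B_5$ is so small that $|\phi|\leq\eps$ and $|s_0|\geq c$ on it.

Let $y_1,\dots,y_M$ be as in the assumption, with $M\leq\sqrt d$, and put $d'=d-q(M-1)$. By \eqref{eq:bergman}, for large $d$ there is $P_a\in H^0(X,L^{d'})$ with $\|P_a\|_{d'}=1$ and
\[
|P_a(y_a)|^2=\sum_\alpha|S^{d'}_\alpha(y_a)|^2\geq e^{-4\eps d}.
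\]
With $\ell_{ab}$ as in \eqref{eq:affine}, the product $\ell_{ab}s_0$ is a global section of $L^q$, whose pointwise norm is at most $C/\delta$. So the section $P_a\prod_{b\neq a}(\ell_{ab}s_0)$ of $L^d$ has norm at most $(C/\delta)^{M-1}$. It vanishes at $y_b$ for $b\neq a$, and its modulus at $y_a$ is at least $c^{M-1}e^{-2\eps d}$. Dividing by its value at $y_a$ proves the claim.
\end{proof}

Fix a compact set $K\subset\Omega$, and cover it by the balls $B_2$ of finitely many such charts. For $1\leq j\leq n$, the function $w_j=\frac1d\log|f_j|-\phi$ does not depend on the frame.

In each chart put $\tilde f_j=e^{2\eps d}f_j$. By \eqref{eq:bergman} and \eqref{eq:max}, almost surely $|f_j|\leq e^{3\eps d}$ on $B_5$ for large $d$. Then the quantity $\Lambda$ for $\tilde f_j$ is at most $1+5d$, and
\begin{equation}\label{eq:w}
|w_j|\leq4\eps+\frac1d\log^-|\tilde f_j| .
\end{equation}

Condition on $f_1,\dots,f_{j-1}$, and apply Theorem \ref{thm:log} to $\tilde f_j$ and $Z_{j-1}$ with $D=s=\sqrt d$. The volume of $Z_{j-1}$ is at most $Cd^{j-1}$, so the hypothesis holds for large $d$. The exceptional probabilities $C\exp(-cd^{1/4})$ are summable. By the Borel--Cantelli lemma, almost surely, for large $d$ and in each chart,
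\[
\int_{B_2}\log^-|\tilde f_j|\,d\sigma_{Z_{j-1}}\leq C_\eps\sqrt d\cdot d^{j-1}.
\]
In particular, no component meeting $K$ is discarded.

Write $T_j=d^{-j}[Z_j]$. Combining the last bound with \eqref{eq:w}, we get
\[
\limsup_{d\to\infty}\int_K|w_j|\,T_{j-1}\wedge\omega^{n-j+1}\leq4\eps\int_X\omega^n .
\]
We let $\eps\to0$ and let $K$ exhaust $\Omega$, along countable sequences. It follows that almost surely $w_jT_{j-1}\to0$ locally in mass.

We finish by induction on $j$, starting from $T_0=1$. Suppose that $T_{j-1}\to\Theta^{j-1}$. On any fixed relatively compact chart and for large $d$, the Poincar\'e--Lelong formula reads
\[
T_j=dd^c(\phi\,T_{j-1})+dd^c(w_jT_{j-1}).
\]
The second term tends to $0$. The currents $T_{j-1}$ are positive and $\phi$ is continuous, so the first term tends to $dd^c(\phi\,\Theta^{j-1})$. This is the Bedford--Taylor product $\Theta^j$. \qed

\appendix

\section{Projections of a random vector}

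The following lemma is a standard application of Talagrand's inequality, in the manner of \cite{TaoVuDet}. We include the proof because no moments are assumed.

\begin{lemma}\label{lem:proj}
Let $\boldsymbol\xi$ have i.i.d.\ coordinates distributed as a non-constant complex random variable $\xi$. There are $c,C>0$, depending only on the law of $\xi$, such that every orthogonal projection $\Pi$ of rank $M$ satisfies $\PP[|\Pi\boldsymbol\xi|\leq1]\leq Ce^{-cM}$.
\end{lemma}

\begin{proof}
We may assume that $M$ is large. Let $\xi'_\alpha,\xi''_\alpha$ be independent copies of $\xi$, and let $\epsilon_\alpha$ be independent random signs. We realize the coordinates as
\[
\xi_\alpha=\tfrac12(\xi'_\alpha+\xi''_\alpha)+\epsilon_\alpha\zeta_\alpha,\qquad\zeta_\alpha=\tfrac12(\xi'_\alpha-\xi''_\alpha).
\]
Choose $K\geq1$ such that $p=\PP[K^{-1}\leq|\zeta_\alpha|\leq K]>0$, and let $J$ be the set of indices for which this event occurs. The numbers $|\Pi e_\alpha|^2$ lie in $[0,1]$ and add up to $M$. By Chernoff's bound, $\sum_{\alpha\in J}|\Pi e_\alpha|^2\geq pM/2$ outside an event of probability $e^{-pM/8}$.

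Suppose that this inequality holds, and condition on everything except the signs indexed by $J$. As a function of these signs, $H=|\Pi\boldsymbol\xi|$ is convex and $K$-Lipschitz, and $\E[H^2]\geq pM/(2K^2)$. Talagrand's inequality \cite{Talagrand} states that
\[
\PP\big[|H-\operatorname{med}H|\geq t\big]\leq4e^{-t^2/(16K^2)}.
\]
Therefore $\operatorname{med}H\geq\E[H^2]^{1/2}-CK\geq c\sqrt M$, and $\PP[H\leq1]\leq4e^{-cM}$.
\end{proof}

\section{Measurability of $Z_j$}

When conditioning on $f_1,\dots,f_{j-1}$, we used that the zero cycles depend measurably on the coefficients. In a local frame,
\[
[Z_j]=\lim_{m\to\infty}\tfrac12\,dd^c\log\big(|f_j|^2+1/m\big)\wedge[Z_{j-1}].
\]
Indeed, a component on which $f_j$ vanishes identically contributes zero for every $m$, and on the other components this is the Poincar\'e--Lelong formula. By induction, $[Z_j]$ is a Borel function of the coefficients. The condition that $y$ is an isolated solution is semialgebraic in $y$ and the coefficients, so the solution counts are Borel as well.

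\end{document}
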